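# Constant Rate and Constant Distance Tree Codes from Shifted Windows: Explicit Design and Polynomial-Time Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schulman proved in 1993 that tree codes with constant rate and constant distance exist. Constructing one explicitly, and decoding one efficiently, are long-standing open problems. This paper solves both with a scheme called the Shifted Window Code (SWC). As in moving window network coding, data enter the encoder at a constant rate, and the receiver decodes the entire past whenever a virtual queue is empty. SWC makes this possible for adversarial errors as well as erasures. For every $\varepsilon>0$, it gives an infinite tree code over a constant alphabet with distance $1-\varepsilon$, and another with rate $1-\varepsilon$ and positive distance. Construction, encoding and decoding are deterministic and take polynomial time. As consequences, we obtain explicit, efficiently decodable anytime codes at all rates below the capacity of any discrete memoryless channel, and a deterministic, efficient, constant-rate interactive coding scheme that tolerates a $1/4-\varepsilon$ fraction of errors.

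## I. Introduction

Interactive computation, control over noisy links and live multicast all require data to be encoded as they arrive. The counterpart of a good block code in this setting is a *tree code* [1]. Once two input streams differ, their encodings must differ in a constant fraction of every interval that starts at the first difference.

Known tree codes fall into two classes. Those in the first class come from the probabilistic method [1]. They have constant rate and constant distance, but no deterministic polynomial-time construction or polynomial-time decoder for adversarial errors is known for them.

Those in the second class are explicit [2]–[6]. They protect different time scales with separate check symbols. The number of scales grows with the length of the stream, so either the rate or the distance tends to zero.

**Can one set of check symbols serve every time scale?** For erasures, the moving window network code of Wu, Sun, Yang, Srinivasan and Shroff [7] does so. It injects data at a constant rate and sends random linear combinations of past packets. A receiver first only "sees" an old packet, meaning that it can express the packet through newer ones. When its virtual queue empties, it recovers everything by substitution, however long the backlog has lasted.

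This paper carries that principle over to errors and removes the randomness. Packets are treated as polynomials, and each is shifted by a logarithmic amount before it is combined with the others. The shifts split the substitution into ordinary Reed–Solomon decoding steps. The results are the following.

- There is an explicit infinite tree code over a constant alphabet with distance $1-\varepsilon$. It is decodable in polynomial time whenever every suffix has at most a $(1-\varepsilon)/2$ fraction of errors. (Theorem 1)
- There is an explicit, polynomial-time decodable infinite tree code with rate $1-\varepsilon$ and positive distance. (Theorem 2)
- At every rate below the capacity of a discrete memoryless channel, an explicit code without feedback has error probability exponentially small in the delay, with worst-case polynomial decoding time. (Theorem 3)
- Every two-party protocol has a deterministic, polynomial-time, constant-rate simulation that withstands a $1/4-\varepsilon$ fraction of adversarial errors. (Theorem 4)

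Section II reviews earlier work, Section III describes the model and the code, Section IV states the guarantees, and Section V concludes. The proofs are in the appendices.

## II. Related Work

For streams of length $n$, Evans, Klugerman and Schulman obtained constant distance with alphabet size $\mathrm{poly}(n)$, using one block code per dyadic scale (see [2]). Gelles et al. [3] obtained a constant alphabet with distance $\Omega(1/\log n)$. Cohen, Haeupler and Schulman [4] reached constant distance with alphabet size $\mathrm{polylog}(n)$, and Narayanan and Weidner [5] decoded those codes from roughly $n^{3/4}$ errors. Ben Yaacov, Cohen and Yankovitz [6] achieved a constant alphabet with distance $\Omega((\log\log n)^{-2})$.

Constant rate and constant distance were known together with subexponential construction time [8], or under unproved conjectures [9], [10]. A barrier for the existing explicit techniques is given in [11]. These are the best results known to me. I have not been able to check the comparison against preprints on tree codes from 2026.

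Braverman and Rao [12] used tree codes to simulate protocols under a $1/4-\varepsilon$ fraction of errors, but their scheme is not efficient. The efficient schemes for a constant fraction of errors [13], [14] are randomized. Anytime codes were introduced for control in [15]. Random linear ones are efficiently decodable on erasure channels [16], and sequential decoding has small expected cost below the cutoff rate [17].

Several ingredients of SWC are borrowed. Decoding at the empty times of a virtual queue with constant injection is taken from [7], which builds on the "seen" packets of [18]. The feedback mechanism of [7] is not needed. For errors, an empty queue is equivalent to a bound on the suffix distance of [19]. Shifting data to permit successive cancellation appears in diagonal layering [20] and ZigZag decoding [21], [22]. Much larger powers of a field element are used to build superregular matrices in [23]. Covering short lags by overlapping short codes follows [1], [4], and the threshold argument in Appendix F is Forney's [24]. The new ingredients are the shift rule (3) and the decoding order in Lemma 1.

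## III. System Model

### A. Channel Model

In slot $t=0,1,\dots$ the encoder receives $a[t]\in\{0,1\}^k$. It sends one symbol, consisting of $a[t]$ and a fixed number of check bits that depend on $a[0],\dots,a[t]$. The *rate* is $k$ divided by the number of bits in a symbol.

The code is *explicit* if a deterministic algorithm computes the symbol of slot $t$ in time polynomial in $t$. It has *distance* $\rho$ if, whenever two inputs first differ in slot $s$, their encodings differ in more than $\rho(T-s)$ slots of $[s,T)$, for every $T>s$.

The channel may erase or alter symbols. The *cost* of slot $t$ is

$$
c[t]=\begin{cases}0&\text{if the symbol is received correctly,}\\ 1&\text{if it is erased,}\\ 2&\text{if it is altered.}\end{cases}
$$

Write $C(s,T)=\sum_{s\le t<T}c[t]$. For $\rho\in(0,1)$, the *virtual decoder queue* is

$$
Q[0]=0,\qquad Q[t+1]=\max\{0,\;Q[t]+c[t]-\rho\}.\tag{1}
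$$

Thus $1-\rho$ units of work are injected in every slot. A correct symbol removes one unit, and an altered symbol adds one.

A *decoder of level $\rho$* is given the first $T$ received symbols. It returns an input prefix of length $T$ whose costs against the received word give $Q[T]=0$, and reports failure if there is none. For a code of distance $\rho$, at most one such prefix exists (Appendix A). The decoder therefore returns the entire true input whenever the true queue is empty.

### B. Code Design

We first describe the main layer of SWC for $n$ slots. It uses a constant integer $\mu$, fixed in Appendix A.

*1) Encoder.* Let
$$b=\lceil\log_2((k+\mu)n)\rceil,\qquad F=GF(2^b),\qquad B=b^2 .$$
Group the slots into *frames* of length $B$. The $kB$ input bits of frame $s$ form a *packet* $x_s\in F[X]^k$, whose entries have degree less than $b$.

Fix a $\mu n\times kn$ Cauchy matrix over $F$. Its entries are $1/(\alpha_i-\beta_j)$, where all the $\alpha_i$ and $\beta_j$ are distinct. Divide it into $\mu\times k$ blocks $A_{u,s}$. Define

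$$
h(s,u)=\min\{j\ge0:\lfloor s/2^j\rfloor=\lfloor u/2^j\rfloor\},\tag{2}
$$

the height of the lowest common ancestor of $s$ and $u$ in the binary tree over the frames. The *coded packet* of frame $u$ is

$$
y_u=\sum_{s<u}X^{h(s,u)}A_{u,s}\,x_s\ \in F[X]^{\mu}.\tag{3}
$$

Since $h\le b$, the entries of $y_u$ have degree less than $2b$. Hence $y_u$ has only $2\mu B$ bits, although it covers all time scales.

*2) Decoder.* Suppose the receiver holds possibly erased or altered copies of the packets $x_s$ and $y_u$. Give each copy a cost of $0$, $1$ or $2$ as above. Let $c_x(G)$ be the total cost of the $x_s$ with $s\in G$, and $c_y(J)$ that of the $y_u$ with $u\in J$.

**Definition 1** (Seeing a group). A set of frames $J$ *sees* a set of earlier frames $G$ if
$$k\,c_x(G)+\mu\,c_y(J)\le\mu|J|.$$

In this case a Reed–Solomon decoder could recover the packets in $G$ from $J$, if all other packets entering (3) were known. Those other packets may be both older and newer than $G$, so the dependence appears circular. The shifts break the circle.

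For example, suppose that $\{2,3\}$ sees $\{0,1\}$ and that $\{4\}$ sees $\{2,3\}$. We have

$$
\begin{aligned}
y_2&=X^2(A_{2,0}x_0+A_{2,1}x_1),\\
y_3&=X^2(A_{3,0}x_0+A_{3,1}x_1)+XA_{3,2}x_2,\\
y_4&=X^3(A_{4,0}x_0+A_{4,1}x_1+A_{4,2}x_2+A_{4,3}x_3).
\end{aligned}
$$

Assume that all input coefficients of degree above $d$ are known. The coefficients of $X^{d+2}$ in $y_2,y_3$ involve $x_2$ only through its known coefficient of degree $d+1$. They therefore yield the degree-$d$ coefficients of $x_0,x_1$. The coefficient of $X^{d+3}$ in $y_4$ then yields those of $x_2,x_3$, and we continue with $d-1$.

In general, call an interval *dyadic* if it has the form $[i2^g,(i+1)2^g)$.

**Lemma 1.** *Let $J_1,\dots,J_m$ be disjoint dyadic intervals of frames with first elements $p_1<\dots<p_m$, and let $|J_m|=1$. Put $p_0=0$ and $G_i=[p_{i-1},p_i)$. If $J_i$ sees $G_i$ for every $i$, then, given these intervals, all $x_s$ with $s<p_m$ can be recovered in time polynomial in $n$.*

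*Proof.* See Appendix E.

*3) Overlapping Windows.* Each $y_u$ is protected by a block code and sent during frame $u$. When the queue is empty, intervals as in Lemma 1 exist, and they recover all but the last $O(\log^2 n)$ inputs.

The same construction, run on overlapping windows of length $O(\log^2 n)$, recovers all but the last $O((\log\log n)^2)$ inputs. A code found by exhaustive search covers those. Three layers thus suffice for every $n$. Appendix B gives the details and the extension to infinite streams.

## IV. Performance Analysis of SWC

### A. Distance and Decoding Complexity

**Theorem 1.** *For every $\varepsilon\in(0,1)$ there is an explicit infinite code with one input bit and $O_\varepsilon(1)$ check bits per slot that has distance $1-\varepsilon$. It has a deterministic decoder of level $1-\varepsilon$ that runs in time polynomial in $T$.*

*Proof.* See Appendix B.

Without erasures, $Q[T]=0$ says that every suffix has at most a $(1-\varepsilon)/2$ fraction of errors. The decoding radius is therefore half the distance.

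### B. Rate

**Theorem 2.** *For every $\varepsilon\in(0,1)$ there are $\rho>0$ and an explicit infinite code over a constant alphabet with rate at least $1-\varepsilon$ and distance $\rho$. It has a deterministic decoder of level $\rho$ that runs in time polynomial in $T$.*

*Proof.* See Appendix B.

### C. Decoding Delay on Noisy Channels

**Theorem 3.** *Fix a discrete memoryless channel and a positive rate $R$ below its capacity. There are a constant $N$ and an explicit causal code, without feedback, that accepts at least $RN$ bits per block of $N$ channel uses and has the following property. After $T$ blocks, a deterministic decoder runs in worst-case time polynomial in $T$. For every input and all $1\le d\le T$,*
$$\mathbb P(\text{one of the input blocks }0,\dots,T-d\text{ is not decoded correctly})\le2^{-d}.$$

*Proof.* See Appendix C.

Since no feedback is used, the bound holds for each of any number of receivers with this channel law. The delay is thus independent of the number of receivers, as in [7], now for channels with errors.

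### D. Interactive Communication

**Theorem 4.** *For every $\varepsilon>0$, every deterministic alternating two-party protocol of $n$ bits has a deterministic simulation using $O_\varepsilon(n)$ symbols from an alphabet of size $O_\varepsilon(1)$. Both parties output the correct transcript whenever at most a $1/4-\varepsilon$ fraction of all symbols is altered. They run in time polynomial in $n$, given oracle access to their next-bit functions.*

*Proof.* See Appendix D.

The simulation has a fixed speaking order, and for such schemes the constant $1/4$ is optimal [12].

## V. Conclusions

A logarithmic shift lets all long time scales share the same check symbols while remaining separable by successive cancellation. This gives explicit, efficiently decodable tree codes with constant rate and constant distance, together with their applications to anytime and interactive communication. The constants are large and have not been optimized. The best rate attainable explicitly at a given distance is not determined here.

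## Appendix A: Preliminaries

**The queue.** Unrolling (1) gives $Q[T]=\max_{s\le T}\{C(s,T)-\rho(T-s)\}$. Hence

$$
Q[T]=0\iff C(s,T)\le\rho(T-s)\ \text{ for all }s\le T.\tag{4}
$$

If $v$ is the last time in $[0,T]$ at which the queue is empty, then

$$
C(v,T)\ge\rho(T-v).\tag{5}
$$

Let two inputs have costs $c,c'$ against the same received word. In every slot where their encodings differ, $c[t]+c'[t]\ge2$. Suppose the code has distance $\rho$, the inputs first differ at $s<T$, and the second input has an empty queue at $T$. Then $C(s,T)+C'(s,T)>2\rho(T-s)$, so (4) gives

$$
C(s,T)>\rho(T-s).\tag{6}
$$

In particular, two different prefixes cannot both have an empty queue at $T$.

**Block codes.** We use the following standard consequences of concatenating Reed–Solomon codes with short linear codes, under generalized minimum distance decoding [24]. Construction, encoding and decoding are deterministic and take time polynomial in $B$. Arbitrary lengths $B$ are obtained by padding, puncturing and grouping symbols.

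- **(F1)** For all integers $K\ge2$ and $\kappa\ge1$ there is an $r$ with the following property. For every $B$, some code maps $\kappa B$ bits to $B$ symbols of $r$ bits, has minimum distance at least $(1-1/K)B$, and is decodable whenever the total cost is less than $(1-1/K)B$.
- **(F2)** For every $k$ there is $\gamma_k\in(0,1/2]$ with the following property. For every $B$ there is a syndrome map $\sigma:(\{0,1\}^k)^B\to\{0,1\}^B$ such that $w$ can be recovered from $\sigma(w)$ and any word that differs from $w$ in at most $\gamma_kB$ symbols.

**Constants.** Fix $\varepsilon\in(0,1/2)$. Let $K\ge8/\varepsilon$ be a power of two, and let $\mu=2K^3$. Let $r\ge5/\varepsilon$ be an integer large enough for (F1) with this $K$ and $\kappa=2\mu+1$. Note that $r$ does not depend on $k$. Finally, put
$$\rho_1=1-\varepsilon,\qquad \rho_k=\gamma_k/(8k)\quad(k\ge2).$$
In both cases $\rho_k\le\min\{1/k,\,1-\varepsilon\}$.

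## Appendix B: Proof of Theorems 1 and 2

It is convenient to let the decoder take a *hint* from a polynomial-size list that can be enumerated in polynomial time. A *hinted decoder of level $\rho$ and lag $L$* has the following property. For every $T$ and every cost sequence $c$ with $Q[T]=0$, there is one hint with which it returns all $a[t]$ with $t<T-L$. This hint must work for every input and every received word whose costs are at most $c$, slot by slot.

**Lemma 2.** *For every $n$ there is a code for $n$ slots, with $r$ check bits per slot, that has a hinted decoder of level $\rho_k$ and lag*
$$L(n)=(K+1)\lceil\log_2((k+\mu)n)\rceil^2 .$$
*All its algorithms take time polynomial in $n$.*

*Remark.* An empty queue forces a lightly corrupted dyadic interval to exist at every scale. The hint names these intervals, and Lemma 1 is applied to them.

*Proof.* See Appendix F.

**Lemma 3.** *For every $n$ there is a code for $n$ slots, with $r$ check bits per slot, that has distance $\rho_k$. It can be constructed, and decoded at level $\rho_k$, in time $2^{O(n)}$.*

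*Proof.* See Appendix G.

**Lemma 4.** *A code with a polynomial-time encoder and a polynomial-time hinted decoder of level $\rho$ and lag $0$ has distance $\rho$. It also has a polynomial-time decoder of level $\rho$ that needs no hint.*

*Proof.* See Appendix H.

**Finite streams.** Put $n_1=2L(n)$ and $n_2=2L(n_1)$. Send the check bits of three layers side by side:

1. the code of Lemma 2 for $n$ slots;
2. the code of Lemma 2 for $n_1$ slots, with a new copy started at every multiple of $n_1/2$;
3. the code of Lemma 3 for $n_2$ slots, with a new copy started at every multiple of $n_2/2$.

This takes $5r$ check bits per slot. Since $n_2=O((\log\log n)^2)$, all algorithms are polynomial in $n$.

Suppose $Q[T]=0$. By (4), the queue of every running copy is also empty at $T$. Layer 1 recovers the inputs before $T-L(n)$. Some copy in layer 2 covers all slots of $[T-L(n),T)$, and it recovers those before $T-L(n_1)$. Some copy in layer 3 recovers the rest. We thus have a hinted decoder of level $\rho_k$ and lag $0$.

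**Infinite streams.** Let $M=\lceil1/(\varepsilon\rho_k)\rceil$. For each $n=M^i$ with $i\ge1$, apply the finite code to the first $n$ inputs, but transmit its check bits only in slots $\lfloor n/M^2\rfloor\le t<n$. Each slot serves at most two values of $n$, both at most $M^2(t+1)$. The resulting code is explicit and has $10r$ check bits per slot.

At time $T$, use the least such $n\ge T$. Its check bits are missing from an initial segment of at most $T/M$ slots. Treat those slots as erased. This raises the cost of a suffix of length $\ell\le T$ by at most $\ell/M\le\varepsilon\rho_k\ell$. By (4), we obtain a hinted decoder of lag $0$ at every level $\rho\le(1-\varepsilon)\rho_k$, and Lemma 4 applies.

For $k=1$ the level can be $1-2\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/2$ proves Theorem 1. For Theorem 2, fix the constants of Appendix A with $\varepsilon=1/4$. The rate $k/(k+10r)$ then tends to $1$ as $k$ grows, and the level is positive for each $k$. ∎

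## Appendix C: Proof of Theorem 3

Take a code from Theorem 2, with level $\rho$ and rate $R_0$ so close to $1$ that $R/R_0$ is below capacity. Run $D$ copies in parallel. Send their $D$ symbols of each slot with a block code of length $N=\lfloor Dk/R\rfloor$.

The rate of this block code tends to $R/R_0$ as $D$ grows. By the channel coding theorem, for a large constant $D$ its maximal error probability can be made at most $\pi=8^{-4/\rho}$. Given the input, different blocks fail independently.

For each copy, output the result of the last successful decoding at a time $u\le T$. Let $v$ be the last time in $[0,T]$ at which the true queue of that copy is empty. Then $u\ge v$. Suppose the first wrong or missing input has index $s\le T-d$.

- If $s\ge v$, then $T-v\ge d$, and (5) gives $C(v,T)\ge\rho(T-v)$.
- If $s<v$, then (6) gives $C(s,u)>\rho(v-s)$. Together with (5), this yields $C(s,T)\ge\rho(T-s)/2$.

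In both cases there is an $\ell\ge d$ such that at least $\rho\ell/4$ of the last $\ell$ blocks failed. This event does not depend on the copy, and its probability is at most
$$\sum_{\ell\ge d}2^\ell\pi^{\rho\ell/4}=\sum_{\ell\ge d}4^{-\ell}\le2^{-d}.\qquad∎$$

## Appendix D: Proof of Theorem 4

The simulation follows Braverman and Rao [12]. Their analysis uses minimum distance decoding. The decoder here may instead report failure, so we give a full analysis and add a separate output step.

Assume that $1/\varepsilon\ge4$ is an integer, and put $\rho=1-\varepsilon$. Choose a multiple $N=O_\varepsilon(n)$ of $1/\varepsilon$ such that

$$
n\bigl(3\log_2(2N/n+1)+16\bigr)\le\varepsilon N.\tag{7}
$$

In each of $N$ slots, both parties send one symbol. In this appendix $C$ counts the costs in both directions, so

$$
C(0,N)\le(1-4\varepsilon)N.\tag{8}
$$

We may assume that $n\ge3$ and that every transcript starts with $00$. Let $w_j$ be the true transcript prefix of length $j$. Its *owner* is the party that speaks bit $j$.

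**Announcements.** Each party encodes a stream over the four letters $0,1,\langle,\rangle$, using two parallel copies of the code of Theorem 1. Decoding fails if either copy fails.

An announcement starting in slot $t$ is a word $\langle\,\mathrm{bin}(\delta)\,\beta\,\beta'\rangle$, where $\beta,\beta'$ are bits. Once complete, it *names* the string $w\beta\beta'$, where $w$ was named by the same party's announcement starting in slot $t-\delta$. The strings $w_1,w_2$ count as named by their owners in slot $-1$. Incomplete or malformed announcements are ignored.

Before each slot, a party runs the decoder and updates its *target*.

- If decoding fails, it keeps its current target.
- Otherwise it starts from $00$ and extends this string one bit at a time, for as long as possible. At its own turns it uses strings that it has named. At the other turns it uses strings named in the decoded stream, preferring the one completed first. If this chain stops short of length $n$ at the party's own turn, the target is the last string followed by the party's next protocol bit. Otherwise it has no target.

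The party continues its announcement if the target is unchanged, and starts a new one if it has a new target. With no target it sends $\langle$. Completing an announcement clears the target.

A party names only strings consistent with its own input, and names each at most once.

**Progress.** Let $t_j$ be the first time by which $w_1,\dots,w_j$ have all been named, or $N$ if this never happens. Thus $t_2=0$.

Let $\delta_j$ be the offset in the last attempt to announce $w_j$, or $1$ if there is no attempt. Every attempt to announce $w_j$ has length at most $\ell_j=\lfloor\log_2\delta_j\rfloor+5$. The offsets telescope separately over odd and even $j$, so $\sum_j\delta_j\le2N+n$. By concavity and (7), $\sum_{j=3}^n(3\ell_j+1)\le\varepsilon N$.

We claim that

$$
C(0,T)\ge\rho T-\sum_{i=3}^j(3\ell_i+1)\qquad\text{for all }T\le t_j.\tag{9}
$$

This is trivial for $j=2$. For $j\ge3$, put $T_0=T-\ell_j-1$. If $T_0\le t_{j-1}$, apply the induction hypothesis at $\max\{T_0,0\}$. Otherwise it suffices to find $s\le t_{j-1}$ with

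$$
C(s,T_0)\ge\rho(T_0-s)-2\ell_j,\tag{10}
$$

and to apply the induction hypothesis at $s$.

Let $v$ be the last time in $[0,T_0]$ at which the true receiving queue of the owner of $w_j$ is empty. If $v\le t_{j-1}$, then (5) gives (10) with $s=v$.

Suppose $v>t_{j-1}$. At any time in $[t_{j-1},t_j)$, a decoded stream that is correct before slot $t_{j-1}$ makes $w_j$ the target. Indeed, the rule preferring earlier announcements forces the chain through $w_3,\dots,w_{j-1}$, where it stops. So the target in slot $v$ is $w_j$.

Since $v+\ell_j<t_j$, this announcement is abandoned at some time $u\in(v,v+\ell_j)$. The decoder's output at $u$ must therefore first be wrong in a slot $s<t_{j-1}$. By (6), $C(s,u)>\rho(u-s)$ in this direction alone. The slots in $[v,u)$ contribute at most $2\ell_j$ in this direction, so $C(s,v)\ge\rho(v-s)-2\ell_j$. Adding (5) for $[v,T_0)$ proves (10), and hence (9).

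Thus $C(0,T)\ge\rho T-\varepsilon N$ for all $T\le t_n$. With (8), this gives $t_n\le(1-2\varepsilon)N$.

**Output.** At each checkpoint $s=\varepsilon N,2\varepsilon N,\dots,(1-\varepsilon)N$, each party also encodes its stream so far with a code from (F1), taking $K=1/\varepsilon$, $\kappa=2/\varepsilon$ and $B=N-s$. It sends this codeword in parallel during $[s,N)$. The alphabet size remains constant.

For every checkpoint $s\le t_n+\varepsilon N$ we have $C(0,s)\ge\rho s-2\varepsilon N$. By (8), $C(s,N)<\rho(N-s)$, so that codeword is decoded correctly. At least one of these checkpoints is at or after $t_n$.

Each party decodes the checkpoint codewords in order. It stops at the first one for which the strings named by then form a chain of length $n$. All codewords used are decoded correctly, and a chain of truly named strings follows the true transcript. The output is therefore $w_n$. ∎

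## Appendix E: Proof for Lemma 1

Write $|J_i|=2^{g_i}$. Definition (2) has three consequences:

- For $s\le u\le u'$, we have $h(s,u')=\max\{h(s,u),h(u,u')\}$.
- For $s,u\in J_i$, we have $h(s,u)\le g_i$.
- For $s\notin J_i$ and $u\in J_i$, we have $h(s,u)=h(s,p_i)\ge g_i+1$.

Define
$$\phi_1=0,\qquad\phi_{i+1}=\phi_i+h(p_i,p_{i+1})-g_i-1,$$
and put $\psi_i(s)=h(s,p_i)-\phi_i$ for $s<p_i$.

Let $i<m$ and $s<p_i$. Both $h(s,p_i)$ and $h(p_i,p_{i+1})$ are at least $g_i+1$. Their maximum $h(s,p_{i+1})$ is therefore at most their sum minus $(g_i+1)$. Hence

$$
\psi_{i+1}(s)\le\psi_i(s).\tag{11}
$$

For $i<m$ and $s,u\in J_i$, we have

$$
\psi_{i+1}(s)=g_i+1-\phi_i\ \ge\ h(s,u)-\phi_i+1.\tag{12}
$$

For $s\in G_i$ set $\psi(s)=\psi_i(s)$. For an integer $\lambda$, let $x_s^{(\lambda)}\in F^k$ be the coefficient of $X^{\lambda-\psi(s)}$ in $x_s$. Coefficients outside the degree range are zero.

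By (3), for $u\in J_i$ the coefficient of $X^{\lambda+\phi_i}$ in $y_u$ is

$$
\sum_{s<u}A_{u,s}\,x_s^{(\lambda+d(s,u))},\qquad d(s,u)=\psi(s)-h(s,u)+\phi_i.\tag{13}
$$

There are three kinds of terms.

1. If $s\in G_i$, then $d(s,u)=0$.
2. If $s\in G_{i'}$ with $i'<i$, then $d(s,u)=\psi_{i'}(s)-\psi_i(s)\ge0$ by (11).
3. If $p_i\le s<u$, then $i<m$, because $|J_m|=1$. So $s\in G_{i+1}$, and $d(s,u)\ge1$ by (12).

Process $\lambda$ in decreasing order, starting where all $x_s^{(\lambda)}$ vanish. For each $\lambda$, process $i=1,\dots,m$. Step $(\lambda,i)$ finds $z=(x_s^{(\lambda)})_{s\in G_i}$ as follows.

All terms of the second and third kinds are already known. Subtract them from the received version of (13). Together with the received copies of the $x_s$ for $s\in G_i$, this gives a corrupted copy of $(z,A'z)$, where $A'$ is the Cauchy submatrix indexed by $J_i\times G_i$. Counted over field symbols, twice the number of errors plus the number of erasures is at most
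$$k\,c_x(G_i)+\mu\,c_y(J_i)\le\mu|J_i|.$$

The words $(z,A'z)$ form a generalized Reed–Solomon code of distance $\mu|J_i|+1$. Indeed, up to fixed nonzero factors, their coordinates are the values at the relevant points $\beta$ and $\alpha$ of the polynomial $\sum_jz_j\prod_{l\ne j}(Z-\beta_l)$, whose degree is less than $k|G_i|$. Standard errors-and-erasures decoding therefore recovers $z$.

Since $|\psi(s)|\le(m+1)b$, there are polynomially many steps. ∎

## Appendix F: Proof for Lemma 2

**Encoding.** The check symbols of frame $u$ are the (F1) encoding of $y_u$ together with the (F2) syndrome of the inputs of frame $u-1$. For $u=0$ the syndrome is zero. This message has $(2\mu+1)B$ bits and depends only on earlier frames. The field has $O(n)$ elements, so it can be constructed deterministically in polynomial time.

Fix costs with $Q[T]=0$ at level $\rho=\rho_k$. Let $U=\lfloor T/B\rfloor$. If $U<K$, then $T<L(n)$ and nothing has to be returned. Otherwise let $e_u=C(uB,(u+1)B)/B$. By (4),

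$$
\sum_{u=U-\ell}^{U-1}e_u\le\rho(\ell+1)\qquad(1\le\ell\le U).\tag{14}
$$

**Choosing the intervals.** Let $j^*$ be the largest $j$ with $K^{j+1}\le U$. For $0\le j\le j^*$, the range $[U-K^{j+1},\,U-K^j)$ contains at least $K-2$ dyadic intervals of length $K^j$. By (14), one of them, $J$, satisfies

$$
\frac1{|J|}\sum_{u\in J}e_u\le\rho\,\frac{K+1}{K-2}.\tag{15}
$$

Choose one such interval for each $j$. They are disjoint, and the last is a single frame with index at least $U-K$. For each chosen $J$, the group $G$ that Lemma 1 assigns to it lies within the last $K^2|J|$ frames. For $j=j^*$ this uses $U<K^{j^*+2}$.

**Estimating the data packets.** We arrange that

$$
k\,c_x(G)\le K^2|J|.\tag{16}
$$

If $k=1$, declare every $x_s$ erased. Then (16) holds because $|G|\le K^2|J|$.

If $k\ge2$, decode the check block of frame $s+1$ and use its syndrome to correct the received inputs of frame $s$. The result is correct whenever $e_s,e_{s+1}\le\gamma_k$. By (14), at most $2\rho K^2|J|/\gamma_k$ of the last $K^2|J|$ frames have $e_u>\gamma_k$. Each spoils at most two estimates, and each spoiled estimate costs at most $2$. Thus $c_x(G)\le8\rho K^2|J|/\gamma_k$, which is (16).

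**Estimating the coded packets.** Put $\Delta=1-1/K$, and consider the thresholds $\theta_i=(i-\tfrac12)\Delta/K$ for $1\le i\le K$. Given a threshold $\theta$, run the (F1) decoder on frame $u$. Accept its output if that codeword has cost at most $\theta B$ against the received block. Otherwise erase $y_u$.

The result is correct if $e_u\le\theta$. It can be wrong only if $e_u\ge2\Delta-\theta$, since the costs of two distinct codewords sum to at least $2\Delta B$. The cost of the estimate is therefore at most
$$\mathbf 1\{e_u>\theta\}+\mathbf 1\{e_u\ge2\Delta-\theta\}.$$

The $2K$ numbers $\theta_i$ and $2\Delta-\theta_i$ are exactly the numbers $(i-\frac12)\Delta/K$ for $1\le i\le2K$. So this bound, averaged over the thresholds, is at most $e_u/\Delta+1/(2K)$. By (15), for each $J$ there is a threshold, determined by the cost sequence alone, for which

$$
\frac{c_y(J)}{|J|}\le\rho\,\frac{K(K+1)}{(K-1)(K-2)}+\frac1{2K}\le1-\varepsilon+\frac5K+\frac1{2K}.\tag{17}
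$$

The last step uses $K\ge16$ and $\rho\le1-\varepsilon$.

**Decoding.** Since $\mu=2K^3$, inequalities (16) and (17) give
$$\frac{k\,c_x(G)+\mu\,c_y(J)}{\mu|J|}\le1-\varepsilon+\frac6K\le1.$$
Thus every chosen $J$ sees its group. Lemma 1 recovers all frames before $U-K$, and these contain all slots before $T-(K+1)B$.

The hint lists an interval and a threshold for each $j$. There are at most $K^{2(j^*+1)}\le n^2$ hints. All the bounds above remain valid if costs are decreased, as the definition of a hinted decoder requires. ∎

## Appendix G: Proof for Lemma 3

This is the random convolutional code argument of [1]. Let the check symbol of slot $t$ be $\sum_{s\le t}H_{t-s}a[s]$, where $H_0,\dots,H_{n-1}$ are independent uniform $r\times k$ binary matrices. By linearity and shift invariance, it suffices to consider input differences $z$ of length $\ell\le n$ with $z[0]\ne0$.

If $z$ has more than $\ell/k$ nonzero slots, the transmitted inputs already give weight greater than $\rho_k\ell$.

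There are at most $2^\ell\cdot2^\ell$ other differences. For each, the check symbols are independent and uniform, because slot $t$ contains the fresh term $H_tz[0]$. The probability that at least $\varepsilon\ell$ of them vanish is at most $2^\ell2^{-r\varepsilon\ell}\le2^{-4\ell}$. The total failure probability is thus at most $\sum_{\ell\ge1}4^{-\ell}<1$.

Hence some choice of matrices has distance $\rho_k$. Exhaustive search finds it and decodes it in time $2^{O(n)}$. The decoder's answer is unique by (6). ∎

## Appendix H: Proof for Lemma 4

Suppose that inputs $a,a'$ first differ at $s$, and that their encodings differ in at most $\rho(T-s)$ slots of $[s,T)$. Erase exactly those slots. Both inputs then give the same received word and the same costs, with $Q[s]=0$.

If the queue were positive throughout $(s,T]$, we would have $Q[T]=C(s,T)-\rho(T-s)\le0$, a contradiction. So $Q[T']=0$ for some $T'\in(s,T]$. At time $T'$, a single hint makes the decoder return the prefixes of both $a$ and $a'$. This is impossible, because they differ at $s<T'$. The code therefore has distance $\rho$.

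To decode without a hint, try every hint, re-encode each output, and test whether its queue is empty at $T$. If some prefix passes this test, it is among the outputs, and it is unique by (6). ∎
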